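\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bm}{\boldsymbol m}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Finite time blow-up for the parabolic regularization\\ of the Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the three-dimensional compressible Euler equations, regularized by adding $\eps\Delta$ to every conservation law, can develop singularities in finite time. The fluid is a barotropic covolume gas with exponent close to one. For every $\eps>0$, the velocity becomes unbounded for an open set of smooth radial data, which includes data of arbitrarily small energy. The density stays bounded. The mechanism is a converging shock that behaves like Rayleigh's collapsing cavity.
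\end{abstract}

\section{Introduction}
The simplest way to regularize the compressible Euler equations is to add a small multiple of the Laplacian to each conservation law. This device underlies the existence theory of entropy solutions (see \cite{DiPerna,CP}), and it is the continuous counterpart of the Lax--Friedrichs scheme. Guermond and Popov \cite{GP} showed that, for any equation of state with convex entropy and positive temperature, it obeys the minimum entropy principle and is compatible with all the generalized entropies. Their analysis assumes that the regularized system has a smooth solution. The assumption looks harmless, since the system is semilinear and uniformly parabolic. For barotropic gases it holds in one space dimension, and it was recently verified for large data in three dimensions when $p=\rho^\gamma$ and $1<\gamma<\frac83$ (see \cite{HMZ,HGL}). Moreover, the implosions that are known for the Navier--Stokes equations \cite{MRRS,BCG} defeat viscosity by sending the density to infinity, which is of no help when the kinematic viscosity is constant. This leaves a basic question: does the parabolic regularization always produce smooth solutions? We show that in three dimensions it does not, even for a gas whose one-dimensional flows are all globally smooth. To our knowledge this is the first example of blow-up for this regularization of gas dynamics.

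The problem is set up in \S\ref{sec:setup}, where we also review earlier work and describe the mechanism. Local estimates that are uniform in the viscosity are derived in \S\ref{sec:local}. They are used in \S\ref{sec:core} to show that the gas ahead of the shock stays undisturbed. The collapse is analyzed in \S\ref{sec:collapse}, which contains our main result, Theorem~\ref{thm:main}: if $p=\kappa(\rho/(1-\rho))^\gamma$ and $\gamma>1$ is close to $1$, then a fast inward radial motion of a gas of uniform density produces an infinite velocity in finite time, and so does every nearby radial datum. The proof is an induction on scales and uses neither a self-similar profile nor a spectral analysis. The scope of the result is discussed in \S\ref{sec:discussion}. The entropy identities that we need are gathered in Appendix~\ref{sec:app}.

\section{The parabolic regularization}\label{sec:setup}

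\subsection{Statement of the problem}
We study the following system in $\R^3$, where $\bm=\rho\bu$ and $E=\rho e+\frac12\rho|\bu|^2$:
\begin{align}
&\partial_t\rho+\nabla{\cdot}\bm=\eps\Delta\rho,\label{mass}\\
&\partial_t\bm+\nabla{\cdot}(\bu\otimes\bm)+\nabla p=\eps\Delta\bm,\label{mom}\\
&\partial_tE+\nabla{\cdot}(\bu(E+p))=\eps\Delta E.\label{energy}
\end{align}
The pressure is that of the isentropic covolume (Noble--Abel) gas, with the maximal density normalized to one:
\begin{equation}\label{eos}
p=\kappa\Big(\frac{\rho}{1-\rho}\Big)^{\gamma},\qquad 0<\rho<1,\quad\kappa>0,\quad\gamma>1.
\end{equation}
We set $v=1/\rho$ and $y=v-1$, so that $p=\kappa y^{-\gamma}$, and we define
\[
e_c=\frac{py}{\gamma-1},\qquad h=\frac{2\sqrt{\gamma\kappa}}{\gamma-1}\,y^{-\frac{\gamma-1}2},\qquad\alpha=\frac{\gamma-1}{2\gamma}.
\]
Then $\partial_ve_c=-p$, $h_v^2=-p_v$ and $\alpha h^2=2e_c$. The law \eqref{eos} derives from the specific entropy $\log(e-e_c)$. This function is strictly concave in $(v,e)$ and increasing in $e$, so the thermodynamic hypotheses of \cite{GP} hold. Since $p$ does not depend on $e$, the equations \eqref{mass}--\eqref{mom} are closed, and we work with them.

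A solution is called smooth on $[0,T]$ if $(\rho-\frac12,\bm)\in C([0,T];H^k)$ for all $k$, and $(\rho,\bm)$ stays in a compact subset of $(0,1)\times\R^3$. By the standard theory of semilinear parabolic systems (see \cite[Chap.~15]{Taylor}), smooth data generate a unique smooth solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $(\rho,\bm)$ leaves every such compact set. We also recall that $\rho$ is bounded below on bounded time intervals as long as $\bu$ is bounded. This follows from Aronson's lower bound \cite{Aronson} applied to \eqref{mass}.

\begin{remark}\label{rem:1d}
In one space dimension the regions $\{h+|u|\le\text{const}\}$ are invariant, see \cite{CCS}. Since $h\to\infty$ as $\rho\to1$, every smooth solution is then global. The singularity of \eqref{eos} at $\rho=1$ therefore does not by itself cause a breakdown.
\end{remark}

\subsection{Earlier results and the mechanism}
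In terms of the mass velocity $\bu-\eps\nabla\log\rho$, the system \eqref{mass}--\eqref{mom} is a Navier--Stokes--Korteweg system, see \cite{Jungel}. The global regularity theorems of \cite{HMZ,HGL} are stated in that form. Radial solutions on annuli that exclude the origin are constructed in \cite{CP}, and global smooth solutions of the related one-dimensional model of Brenner are obtained in \cite{EEK}. In the other direction, the implosions of \cite{MRRS,BCG} have been extended to degenerate viscosities \cite{CLZ}, to a Korteweg model \cite{HG} and to heat conducting gases \cite{NSF}. In an implosion the density is unbounded, which is impossible here.

The mechanism that we use goes back to Rayleigh \cite{Rayleigh}. Zababakhin \cite{Zab} found that it survives viscosity in an incompressible liquid, and its compressible versions are studied by similarity methods in \cite{Hunter,WR,BSRB}. Here is the formal picture. A strong shock at radius $R(t)$ moves into gas at rest of density $\frac12$ and compresses it to a density close to $1$. Behind the shock the flow is nearly incompressible, with inward velocity $Q/r^2$, where $Q=\frac12R^2|\dot R|$. The impulse $J=\int_R^\infty Qr^{-2}\,dr=Q/R$ satisfies $\dot J=\frac12Q^2R^{-4}$, whence $J\propto R^{-1/4}$. Thus the Reynolds number $J/\eps$ increases as the shock converges. To turn this into a proof, one must show that no gap opens behind the shock and that no precursor reaches the center first, whatever happens at larger scales.

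\subsection{Radial flows}
From now on $\rho=\rho(r,t)$ and $\bu=-w(r,t)\bx/r$ with $r=|\bx|$, so that $w$ is the inward velocity. The equations become
\begin{align}
\partial_t(r^2\rho)&=\partial_r(r^2\rho w+\eps r^2\rho_r),\label{rmass}\\
\partial_t(\rho w)&=\partial_r(\rho w^2+p)+2\rho w^2/r+\eps\,\partial_r\big(r^{-2}\partial_r(r^2\rho w)\big).\label{rmom}
\end{align}
We also use the mass coordinate $\mu(r,t)=\int_0^r\rho s^2\,ds$, and we note that $r^3\ge3\mu$. A subscript $t$ denotes differentiation at fixed $\mu$. With $V=r^3/3$, $q=r^2w$ and $\cA f=(\rho^2r^4f_\mu)_\mu$, we have $V_\mu=v$ and
\begin{equation}\label{lag}
V_t=-q-\eps r^4\rho_\mu,\qquad v_t=-q_\mu+\eps\cA v,\qquad w_t=r^2p_\mu+\eps\cA w-\frac{2\eps w}{r^2}.
\end{equation}
We define two potentials and the accumulated momentum flux:
\[
\Phi=\int_0^r\rho w\,ds=\int_0^\mu\frac w{r^2}\,d\mu',\qquad\Psi=\int_0^\mu w\,d\mu',\qquad F(b,t)=\int_0^t\!\!\int_0^b(\rho w^2+p)\,dr\,dt'.
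\]

\subsection{Scaling and calm balls}
The change of units $\bx=a\bx'$, $t=\tau t'$, $\bu=a\bu'/\tau$ preserves the equations, with
\begin{equation}\label{scaling}
\eps'=\eps\tau/a^2,\qquad\kappa'/\eps'^2=a^2\kappa/\eps^2,\qquad F'=\tau a^{-3}F.
\end{equation}
We say that the ball $B_a=\{r\le a\}$ is \emph{$\sigma$-calm} at time $t$ if
\[
|\rho-\tfrac12|\le\sigma\quad\text{and}\quad|\bm|\le\sigma\eps/a\quad\text{in }B_a.
\]
\emph{Calm} means $\frac14$-calm. These notions are invariant under changes of units and pass to smaller balls. We will also need a rough bound on
\[
\cK(T)=\sup_{t\le T}\int_0^1\rho(w^2+e_c)r^2\,dr+\int_0^T\sup_{r\le1}\,r^4\rho^2(w^2+e_c)\,dt.
\]
If $a\le1$, the change of units multiplies $\cK$ by at most $\max(\tau^2a^{-5},\tau a^{-6})$.

Until Theorem~\ref{thm:main}, all times belong to $[0,4]$ and we assume that
\begin{equation}\label{standing}
1<\gamma\le\tfrac{15}{14},\qquad\kappa\le\tfrac1{16}(\gamma-1)^2\eps^2.
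\end{equation}
Then $\alpha\le\frac1{30}$. In a calm ball $B_a$ we have $|w|\le\eps/a$, $h\le\eps$ and $p\le\eps^2$. The letters $C$ and $c$ denote positive constants that do not depend on $\eps$, $\kappa$, $\gamma$ or the solution. They may depend on the radius of a ball that is assumed to be calm, and $\eps$ is taken small in terms of that radius. A \emph{numerical} constant depends on nothing. The averages $\av{\cdot}$, $\av{\cdot}'$ and the variable $\zeta=h\xi$ are defined in Appendix~\ref{sec:app}.

\section{Local estimates}\label{sec:local}
We show in this section that the flux $F$ controls the solution, uniformly in $\eps$.

\subsection{The impulse}
Fix a smooth function $\phi$ on $[0,\infty)$ such that $\phi(0)=1$, $\phi'<0$ on $[0,2)$ and $\phi=0$ on $[2,\infty)$. Let $c_0=\min_{[0,1]}|\phi'|$ and
\[
I_b(t)=\int_0^\infty\rho w\,\phi(r/b)\,dr.
\]
The use of such an averaged momentum is in the spirit of Sideris \cite{Sideris}.

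\begin{lemma}[Impulse]\label{lem:impulse}
Let $r_1\le b\le2$, and assume that $B_{r_1}$ is calm on $[t_1,t_2]$. Then
\begin{align}
I_b(t_2)-I_b(t_1)&\ge c_0b^{-1}\big(F(b,t_2)-F(b,t_1)\big)-C\eps,\label{mono}\\
(t_2-t_1)\,I_b(t_1)&\le b^2+C\eps.\label{life}
\end{align}
Moreover, there is a numerical constant $\mu_*>0$ with the following property. If $t_1=0$, $r_1\le\frac14$ and $B_1$ is calm at time $0$, then $\mu(\frac12,t)\ge2\mu_*$ on $[0,t_2]$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth with compact support in $[0,\infty)$, and let $\psi(r)=\int_r^\infty\chi s^{-2}ds$. By \eqref{rmass} and $0<\rho<1$,
\begin{equation}\label{masstest}
\Big|\frac d{dt}\int\rho\psi r^2\,dr-\int\rho w\chi\,dr\Big|\le\eps\big(|\chi(0)|+\|\chi'\|_{L^1}\big).
\end{equation}
If $\chi$ is supported in $[r_1/4,4]$, then \eqref{rmom} gives
\begin{equation}\label{momtest}
\Big[\int\rho w\chi\,dr\Big]_{t_1}^{t_2}=\iint\Big(\frac{2\rho w^2\chi}r-(\rho w^2+p)\chi'\Big)dr\,dt+O(\eps\|\chi\|_{C^3}).
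\end{equation}
Indeed, the viscous term is $\eps\iint\rho w(\chi''-2\chi'/r)\,dr\,dt$, and this integral is bounded by means of \eqref{masstest}. We obtain \eqref{mono} by taking for $\chi$ the function $\phi(r/b)$ cut off inside $B_{r_1}$. The calm ball contributes $O(\eps)$.

Now use \eqref{masstest} with $\chi=\phi(r/b)$. Then $0\le\psi\le1/r$ and $\int\psi r^2dr\le b^2$. Since $I_b(t)\ge I_b(t_1)-C\eps$ on $[t_1,t_2]$, integration in time gives \eqref{life}. For the last statement take $b=\frac14$. Then $I_b\ge-C\eps$, and therefore
\[
\frac14\int\psi r^2dr-C\eps\le\int\rho(r,t)\psi r^2dr\le\int_0^{\mu(1/2,t)}(3\mu)^{-1/3}\,d\mu.\qedhere
\]
\end{proof}

\subsection{Entropy bounds}
In this subsection we assume that, for some $0<r_1\le b\le1$ and $\bar\mu>0$,
\begin{equation}\label{setting}
\begin{gathered}
B_1\text{ is calm at time }0,\qquad B_{r_1}\text{ is calm on }[0,T],\\
r(\bar\mu,t)\le b\text{ on }[0,T],\qquad\cK(T)\le\eps^{-20}.
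\end{gathered}
\end{equation}
The next lemma is an integral version of a maximum principle for the Riemann invariants $h\pm w$, with a barrier that depends on $\Psi$.

\begin{lemma}[Entropy Barrier]\label{lem:barrier}
Let $\mu_2\le\bar\mu$, $d=\mu_2-\mu$ and $H\ge\eps$. Assume that $|\Phi|\le H$ for $\mu\le\mu_2$ and $t\le T$. Then there are $N\ge90$ and $C$, depending only on $r_1$, such that
\[
\sup_{t\le T}\int_0^{\mu_2}d^N\av{(|w|+\zeta-CH/d)_+^4}\,d\mu+\int_0^T\!\!\int_0^{\mu_2}d^Np\,\av{(|w|+\zeta-CH/d)_+^3}'\,d\mu\,dt\le C\eps H^4.
\]
\end{lemma}

\begin{proof}
We have $|\Psi|\le2H$, because $\Psi=r^2\Phi-\int_0^r2s\Phi\,ds$. Moreover, \eqref{lag} gives
\begin{equation}\label{Psit}
\Psi_t=r^2p-\int_0^r2sp\,ds+\eps\rho^2r^4w_\mu-2\eps\Phi.
\end{equation}
Set $\Gamma_0=4/r_1^3$, $K=20\Gamma_0$ and $f=e^{K\mu}/d$. We choose $N$ large in terms of $r_1$, and then $\lambda$ large in terms of $r_1$ and $N$. Define
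\[
Z^-=\lambda Hf,\qquad Z^+=\lambda f\,(12H-\Psi),\qquad s^\pm=\pm w+\zeta-Z^\pm,
\]
so that $10Z^-\le Z^+\le14Z^-$. We apply Lemma~\ref{lem:entropy} to $\eta^\pm=\av{S(s^\pm)}$, with $S(s)=s_+^4/12$ and $\theta=d^N$. If $\lambda$ is large, then $\eta^\pm$ vanish at $t=0$ and in $B_{r_1}$. They also vanish near $d=0$. All the integrals below are thus restricted to $r_1\le r\le1$. We put $M=|w|+\sqrt{e_c}+Z^-$. By \eqref{moments},
\begin{equation}\label{Mbound}
M^4\le C\big(\eta^++\eta^-+(Z^-)^4\big).
\end{equation}

\emph{Pressure terms.} Where $\rho\ge\frac12$, the coefficient $\Gamma=2v/r^3$ is at most $\Gamma_0$. Where $\rho<\frac12$, we have $p\Gamma\le\Gamma_0\kappa$. There the terms that contain $\Gamma$ are bounded by $C\kappa\theta M^3\le C\eps\theta M^4$, and we count them among the errors. Hence we may assume that $0\le\Gamma\le\Gamma_0$. We discard the negative integral in \eqref{Psit}, and we use \eqref{etaz} for the term $r^2p$. The terms proportional to $p$ are then $\theta r^2p\av{P^\pm}'$, where
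\begin{align*}
P^+&=(s^+)_+^2\Big[\lambda f\Big(-w+\frac{s^+}3+\alpha\zeta\Big)+\Big(\frac Nd-\Gamma\Big)\frac{s^+}3+\Big(K+\frac1d\Big)Z^++\Gamma w\Big],\\
P^-&=(s^-)_+^2\Big[-\Big(\frac Nd-\Gamma\Big)\frac{s^-}3-\Big(K+\frac1d\Big)Z^-+\Gamma w\Big].
\end{align*}

Suppose that $s^+>0$. Then $s^+$ and $Z^+$ are at most $w+\zeta$. If $\lambda$ is large, the last three terms in the bracket of $P^+$ add up to at most $\lambda f(|w|+|\zeta|)/200$. There are two cases.
\begin{itemize}
\item If $\zeta\le\frac32w$, then $w>0$ and $|\zeta|\le\frac32w$. The bracket is at most $-\lambda fw/10\le-\lambda fs^+/25$.
\item If $\zeta>\frac32w$, then $|w|\le\zeta$ and $\zeta-w\ge(\zeta+w)/5\ge2Z^-$. Hence $s^-\ge(\zeta-w)/2\ge\zeta/6$. Moreover $s^+\le2\zeta$, and the bracket is at most $2\lambda f\zeta$.
\end{itemize}
In all cases, with a numerical constant $C_0$,
\[
P^+\le\lambda f\big(-\tfrac1{25}(s^+)_+^3+C_0(s^-)_+^3\big).
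\]
Next let $N\ge120\Gamma_0$. Then $P^-\le-\frac N{12d}(s^-)_+^3$, unless $s^->0$ and $\Gamma_0w>KZ^-+Ns^-/12$. In the exceptional case $Z^-<w/20$, $s^-<12\Gamma_0w/N$ and $\zeta>w$, so that $s^+\ge2w-14Z^-\ge w$. In all cases,
\[
P^-\le-\frac N{12d}(s^-)_+^3+\frac{144\Gamma_0^3}{N^2}(s^+)_+^3.
\]
Since $1\le f\le e^K/d$, we conclude that, for $N$ and then $\lambda$ large enough,
\[
P^++\lambda e^KP^-\le-(s^+)_+^3-(s^-)_+^3.
\]

\emph{Viscous terms.} The third term in \eqref{Psit} contributes $\eps\lambda\theta f\av{S'}\rho^2r^4w_\mu$. By the Cauchy--Schwarz inequality and \eqref{moments},
\[
\av{S'}^2\le2\av{(1-\xi^2)S''}\,\av{S/(1-\xi^2)}\le CM^4\av{(1-\xi^2)S''}.
\]
This contribution is therefore absorbed by the dissipation in \eqref{entineq}, up to $C\eps d^{N-2}\rho^2M^4$. Since $|Z^\pm_\mu|\le CM/d$, the last integrand in \eqref{entineq} obeys the same bound. The remaining terms are bounded by $C\eps d^NM^4$.

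Let $\mathcal J=\int\theta(\eta^++\lambda e^K\eta^-)\,d\mu$. Where $d\ge\sqrt\eps$ we use $\eps d^{N-2}\le d^N$ and \eqref{Mbound}. Where $d\le\sqrt\eps$ we use $\eps d^{N-2}\le\eps^{N/2}$. Since $\int d^{N-2}(Z^-)^4d\mu\le CH^4$, we find
\[
\frac{d\mathcal J}{dt}+c\int\theta p\,\av{(s^+)_+^3+(s^-)_+^3}'\,d\mu\le C\mathcal J+C\eps H^4+C\eps^{N/2}\int\rho^2(w^4+e_c^2)\,d\mu.
\]
The time integral of the last term is at most $C\eps^{N/2}\cK^2\le C\eps^5\le C\eps H^4$. Gronwall's lemma completes the proof.
\end{proof}

\begin{proposition}[Local Bounds]\label{prop:local}
Assume \eqref{setting}, and assume that $F(b,T)\le g$ with $g\ge\eps$. Let $0<\ell<\bar\mu$ and $G=C\ell^{-C}g$, with $C$ large enough. Then the following bounds hold, the integrals in $\mu$ being taken over $(0,\bar\mu-\ell)$:
\begin{gather}
\sup_{t\le T}\int(w^4+e_c^2)\,d\mu\le G^4,\qquad\eps\iint\rho^2r^4w_\mu^2\,d\mu\,dt\le G^2,\label{loc1}\\
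\sup_{t\le T}\int\av{(|w|+\zeta-G)_+^4}\,d\mu+\iint p\,\av{(|w|+\zeta-G)_+^3}'\,d\mu\,dt\le\eps G^4.\label{loc2}
\end{gather}
\end{proposition}

\begin{proof}
Let $r_1\le r\le b$ and $0<\tau\le r_1/4$. We apply \eqref{momtest} with a cutoff $\chi$ that is supported in $[r_1/4,r]$ and equals $1$ on $[r_1/2,r-\tau]$. This gives $|\int\rho w\chi|\le C\tau^{-3}g$. By H\"older's inequality on $[r-\tau,r]$,
\[
|\Phi(r,t)|\le C\tau^{-3}g+C\tau^{3/4}\|w(\cdot,t)\|_{L^4(0,\mu(r,t))}.
\]
Let $H(\mu')$ be $g$ plus the supremum of $|\Phi|$ over $\mu\le\mu'$ and $t\le T$. It is finite. For $\mu'<\mu''\le\bar\mu$, Lemma~\ref{lem:barrier} gives $\|w\|_{L^4(0,\mu')}\le C(\mu''-\mu')^{-N/4}H(\mu'')$. With a suitable choice of $\tau$, we obtain
\[
H(\mu')\le\tfrac12H(\mu'')+C(\mu''-\mu')^{-C}g.
\]
The usual iteration \cite[Chap.~V, Lemma~3.1]{Giaquinta} removes the first term on the right, so that $H(\bar\mu-\ell/4)\le C\ell^{-C}g$. Lemma~\ref{lem:barrier} now yields \eqref{loc2} and the first bound in \eqref{loc1} on $(0,\bar\mu-\ell/2)$.

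On that interval $\iint p\,d\mu\,dt\le g$, and \eqref{loc2} then implies $\iint p|w|\,d\mu\,dt\le CG^2$. Let $\chi(\mu)$ equal $1$ for $\mu\le\bar\mu-\ell$ and vanish for $\mu\ge\bar\mu-\ell/2$. We multiply the last two equations in \eqref{lag} by $-\chi^2p$ and $\chi^2w$, and we add them. Young's inequality gives
\[
\frac d{dt}\int\chi^2(\tfrac12w^2+e_c)+\frac\eps2\int\chi^2\rho^2r^4w_\mu^2\le C\ell^{-1}\int\chi p|w|+C\eps\int\chi_\mu^2(w^2+e_c).
\]
The initial energy is $O(\eps^2)$. The second bound in \eqref{loc1} follows after enlarging $G$.
\end{proof}

\section{Protection of the core}\label{sec:core}
We now prove that a small flux cannot disturb the center of a calm ball. The argument is an iteration of De Giorgi type.

\begin{proposition}[Calm Core]\label{prop:core}
There is a numerical constant $g_0>0$ with the following property. Let $T\le1$, $\sigma\le\frac18$ and $\cK(T)\le\eps^{-20}$. If $B_1$ is $\sigma$-calm at time $0$ and $F(1,T)\le g_0$, then $B_{1/4}$ is $(\sigma+C\eps^{1/8})$-calm on $[0,T]$.
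\end{proposition}

\begin{proof}
By continuity, we may assume in addition that $B_{1/4}$ is calm on $[0,T]$.

\emph{Step 1.} Let $\frac9{10}\le b\le1$, $\ell\le\frac1{100}$ and $\eps\le g\le c\ell^3$, with $c$ small. We claim that
\begin{equation}\label{recursion}
F(b,T)\le g\quad\Longrightarrow\quad F(b-4\ell,T)\le C\ell^{-C}g^{4/3}.
\end{equation}
Test \eqref{rmass} with a function that decreases from $1$ to $0$ on $[r,r+g^{1/3}]$, and use the Cauchy--Schwarz inequality. This shows that $|\mu(r,t)-\mu(r,0)|\le Cg^{1/3}$ for $\frac18\le r\le b-g^{1/3}$. The initial density is at least $\frac14$. Hence the particles $\mu=\text{const}$ that start in $[\frac16,b-\ell]$ move by at most $Cg^{1/3}\le\ell/2$. Proposition~\ref{prop:local} therefore applies to the particles that start in $B_{b-2\ell}$, with $G=C\ell^{-C}g$.

Let $\chi(\mu)$ equal $1$ for the particles that start in $[\frac15,b-3\ell]$, and vanish for those that start outside $[\frac16,b-2\ell]$. Let $D=V(\mu,0)-V(\mu,t)$ and $v_0=v(\mu,0)$. Then $D_\mu=v_0-v$, and $|D|\le Cg^{1/3}$ on the support of $\chi$. Differentiating $\int\chi Dw\,d\mu$ in time gives
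\begin{multline*}
\iint\chi r^2p\,(v_0-v)=-\Big[\int\chi Dw\Big]_0^T+\iint\big(\chi r^2w^2-pD(\chi r^2)_\mu\big)\\
-\eps\iint\big(\rho(\chi r^4w)_\mu+(\chi D)_\mu\rho^2r^4w_\mu+2\chi Dwr^{-2}\big).
\end{multline*}
We have $r_\mu=v/r^2$, $\rho|v_0-v|\le C$, and $\iint pv\,d\mu\,dt\le g$ on the support of $\chi$. By \eqref{loc1}, the right-hand side is at most
\[
C\ell^{-1}\big(g^{1/3}G+G^2+g^{4/3}+\sqrt\eps\,G\big)\le C\ell^{-C}g^{4/3}.
\]
On the left, $v_0\ge\frac43$ implies $p(v_0-v)\ge pv/9-C\kappa$, as one sees by separating the cases $v\le\frac65$ and $v>\frac65$. Since $v\,d\mu=r^2dr$, this bounds $\iint p\,dr\,dt$ over $\frac14\le r\le b-4\ell$. The term $\rho w^2$ contributes $CG^2$, and the calm ball contributes $C\eps^2$. This proves \eqref{recursion}.

\emph{Step 2.} Let $\ell_j=2^{-j}/100$, $b_0=1$, $b_{j+1}=b_j-4\ell_j$ and $g_j=g_0L^{-j}$. Choose the numerical constant $L$ large, and then $g_0$ small. As long as $g_j\ge\eps$, \eqref{recursion} shows that $F(b_j,T)\le g_j$ implies $F(b_{j+1},T)\le g_{j+1}$. Hence $F(\frac9{10},T)\le\eps$. We apply Proposition~\ref{prop:local} as in Step 1, now with $g=\eps$, and we use the calmness of $B_{1/4}$. This gives
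\[
\sup_{t\le T}\int_{B_{1/2}}\rho|\bu|^4\,d\bx\le C\eps^4.
\]

\emph{Step 3.} For $t\le1$, the heat kernel in $\R^3$ satisfies
\[
\Big\|\int_0^te^{\eps(t-s)\Delta}(\nabla{\cdot}f_1+f_2)\,ds\Big\|_{L^\infty}\le C\eps^{-7/8}\sup_s\|f_1\|_{L^4}+C\eps^{-3/4}\sup_s\|f_2\|_{L^2}.
\]
Let $\vartheta$ be a cutoff supported in $B_{1/2}$ and equal to $1$ on $B_{1/3}$. Then $\vartheta(\rho-\frac12)$ solves a heat equation whose source has this form, with $\|f_1\|_{L^4}+\|f_2\|_{L^2}\le C\eps$. Hence $|\rho-\frac12|\le\sigma+C\eps^{1/8}$ in $B_{1/3}$. In particular $\rho\ge\frac14$ and $p\le\eps^2$ there.

Now let $\vartheta$ be supported in $B_{1/3}$ and equal to $1$ on $B_{1/4}$. The source in the equation for $\vartheta\bm$ satisfies $\|f_1\|_{L^4}\le C\eps\|\vartheta\bm\|_{L^\infty}+C\eps^2$ and $\|f_2\|_{L^2}\le C\eps^2$. Therefore
\[
\sup_t\|\vartheta\bm\|_{L^\infty}\le\sigma\eps+C\eps^{1/8}\sup_t\|\vartheta\bm\|_{L^\infty}+C\eps^{9/8},
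\]
and the conclusion follows.
\end{proof}

By \eqref{scaling} with $\tau=3$, we deduce the following form of the result.

\begin{corollary}\label{cor:core}
Fix $a\le1$. Let $T\le3$, $\sigma\le\frac18$ and $\cK(T)\le\eps^{-19}$. If $B_a$ is $\sigma$-calm at time $0$ and $F(a,T)\le g_0a^3/3$, then $B_{a/4}$ is $(\sigma+C\eps^{1/8})$-calm on $[0,T]$.
\end{corollary}

\section{The collapse}\label{sec:collapse}
We first identify the limit of the flow as $\eps\to0$ and $\gamma\to1$. We then use this limit to pass from one scale to the next. Throughout, $R_*=(6\mu_*)^{1/3}\le\frac12$ and $r_*=R_*/32$.

\subsection{The inviscid limit}\label{sec:limit}
Fix $0<\delta\le R_*/100$ and $A\ge1$. Constants in this subsection may depend on $\delta$ and $A$. We consider a sequence of solutions, defined on $[0,T_n]$ with $T_n\le3$ and $T_n\to T$, along which $\eps\to0$, $\gamma\to1$ and $\sigma\to0$. The index $n$ is usually omitted. We assume that
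\begin{equation}\label{sequence}
\begin{gathered}
B_1\text{ is $\sigma$-calm at time }0,\qquad B_\delta\text{ is $\sigma$-calm on }[0,T_n],\\
F(\tfrac12,T_n)\le A,\qquad\cK(T_n)\le\eps^{-19}.
\end{gathered}
\end{equation}
The particles $\mu\le\mu_1:=\delta^3/12$ stay in $B_\delta$. By Lemma~\ref{lem:impulse}, the particles $\mu\le2\mu_*$ stay in $B_{1/2}$. Thus \eqref{loc1}--\eqref{loc2} hold on $(0,\frac32\mu_*)$ with a fixed $G\ge1$. On that interval we also have $\iint pv\,d\mu\,dt\le A$.

As $\gamma\to1$, the law of $\zeta/\sqrt{2e_c}$ tends to the standard Gaussian for both averages. So, for each $a>0$, there is $c_a>0$ such that for large $n$ and $e_c\ge a$,
\[
\av{(\zeta-G)_+^4}\ge c_ae_c^2,\qquad\av{(\zeta-G)_+^3}'\ge c_ae_c^{3/2}.
\]
Since $a$ is arbitrary and $pv\le2p+2\kappa$, \eqref{loc2} implies
\begin{equation}\label{small}
\sup_t\int\big((|w|-G)_+^4+e_c^2\big)\,d\mu\to0,\qquad\iint pv\sqrt{e_c}\,d\mu\,dt\to0.
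\end{equation}
This is the only place where $\gamma\to1$ is needed.

Next we multiply the equation for $v$ by $\chi^2\rho$, where $\chi$ is a cutoff supported in $(0,\frac32\mu_*)$. Since $\log v\ge0$ and $\int v\,d\mu\le1$, we get
\[
\eps\iint\chi^2r^4\rho_\mu^2\le C+C\iint\chi^2\rho|q_\mu|\le C\eps^{-1/2}.
\]
Hence, on $(\mu_1/4,\mu_*)\times(0,T_n)$,
\begin{equation}\label{viscsmall}
\eps\rho_\mu\to0\quad\text{and}\quad\eps\rho w_\mu\to0\quad\text{in }L^2.
\end{equation}
On the same set, \eqref{lag} gives
\begin{equation}\label{wr2}
\Big(\frac w{r^2}\Big)_t=p_\mu+\frac{2q^2}{r^7}+(\eps\rho^2r^2w_\mu)_\mu+\mathcal R,\qquad\mathcal R=\frac{2\eps}r\Big(\rho w_\mu+w\rho_\mu-\frac w{r^3}\Big)\to0\ \text{in }L^1.
\end{equation}

The following one-sided estimate is an analogue of Oleinik's inequality \cite{Oleinik}. It says that in the limit the gas never expands.

\begin{lemma}[No Expansion]\label{lem:oleinik}
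For any times $t_n\in[0,T_n]$, a subsequence of $q(\cdot,t_n)$ converges strongly in $L^2(0,\mu_*)$ to a nondecreasing function with values in $[0,G]$.
\end{lemma}

\begin{proof}
Fix $\mu_2\in(\mu_1/2,\mu_*)$ and $a>0$. With $\omega=\mu_2-\mu$, set
\[
X=\int_\mu^{\mu_2}\frac\omega{r^4},\qquad Y=\int_\mu^{\mu_2}\frac{\omega q}{r^4},\qquad\bar q=\frac{Y+a}X,\qquad Z=\frac{\bar q}{r^2},\qquad k=\frac\omega{r^4X}.
\]
On $[\mu_2-\ell,\mu_2)$ we have $|Y|\le C\ell^{7/4}$ and $X\le C\ell^2$. So $Z\ge2G$ there if $\ell$ is small. Let $\theta$ be the square of a cutoff that equals $1$ on $[\mu_1/2,\mu_2-\ell]$ and is supported in $[\mu_1/4,\mu_2-\ell/2]$. On its support $k$, $Z$ and $1/X$ are bounded. Moreover $\bar q_\mu=k(\bar q-q)$, so that
\begin{equation}\label{Zmu}
Z_\mu+\Gamma w=(k-\Gamma)(Z-w),\qquad\Gamma=2v/r^3.
\end{equation}
By \eqref{lag}, \eqref{viscsmall} and \eqref{wr2}, up to errors that tend to zero in $L^1_tL^2_\mu$,
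\[
X_t=\int_\mu^{\mu_2}\frac{4\omega q}{r^7},\qquad Y_t\ge-\omega p+\int_\mu^{\mu_2}\frac{2\omega q^2}{r^7},\qquad r_t=-w.
\]
We use $2q^2-4\bar qq\ge-2\bar q^2$ and $\int_\mu^{\mu_2}\omega r^{-7}\le X/r(\mu)^3$. Up to errors of the same kind, we obtain $\bar q_t\ge-r^4kp-2\bar q^2/r^3$ and
\begin{equation}\label{Zt}
Z_t\ge-r^2kp+2Z(w-Z)/r.
\end{equation}

We apply Lemma~\ref{lem:entropy} to $\eta=\av{S(s)}$, with $S(s)=s_+^2/2$ and $s=w+\zeta-Z$. Note that $\eta=0$ at $t=0$ for large $n$. We examine the terms in turn.
\begin{itemize}
\item The pressure term containing $\theta_\mu$ tends to zero in $L^1$. This holds near $\mu_1/2$ because $p\le\eps^2$ there, and near $\mu_2$ because of $Z\ge2G$ and \eqref{loc2}.
\item We use \eqref{Zmu}, \eqref{Zt}, \eqref{etaz} and the identities $Z-w=\zeta-s$ and $S'=sS''$. The other pressure terms add up to
\[
\theta r^2p\,\av{S''\big(-\Gamma s+(k-\Gamma)(\zeta-s)+k(s+\alpha\zeta)\big)}'=\theta r^2p\,\big((1+\alpha)k-\Gamma\big)\av{\zeta S''}'.
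\]
This is at most $Cpv\sqrt{e_c}$, which tends to zero in $L^1$ by \eqref{small}.
\item The last term of \eqref{Zt} contributes at most $C\theta\av{s_+}|w-Z|\le C\theta(\eta+e_c)$.
\item The errors in \eqref{Zt} are multiplied by $\av{s_+}$, which is bounded in $L^\infty_tL^2_\mu$. The remaining viscous terms are at most $C\eps$ after integration, because $\rho|Z_\mu|\le C(1+|w|)$.
\end{itemize}
By Gronwall's lemma, $\sup_t\int\theta\eta\to0$. By Jensen's inequality, $\sup_t\int\theta(q-\bar q)_+^2\to0$.

We now extract a subsequence along which $q(\cdot,t_n)$ converges weakly in $L^4$ to some $q^*$ and generates a Young measure, and along which the monotone functions $r(\cdot,t_n)$ converge a.e. Let $m(\mu,\mu_2)$ be the limit of $Y/X$. It is a weighted mean of $q^*$ over $(\mu,\mu_2)$. Since $a$ and $\ell$ are arbitrarily small, the Young measure at a.e.\ $\mu>\mu_1/2$ is supported in $(-\infty,m(\mu,\mu_2)]$ for every rational $\mu_2>\mu$. At Lebesgue points, $m(\mu,\mu_2)\to q^*(\mu)$ as $\mu_2\downarrow\mu$. So the Young measure is supported below its mean. It is therefore a Dirac mass, and the convergence is strong.

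Finally, $q^*\le m$ implies $\partial_\mu m\ge0$. Thus $q^*(\mu)\le m(\mu',\mu_2)$ for a.e.\ $\mu<\mu'<\mu_2$, and letting $\mu_2\downarrow\mu'$ shows that $q^*$ is nondecreasing. It vanishes on $(0,\mu_1)$, and $q^*\le G$ by \eqref{small}.
\end{proof}

\begin{lemma}[No Gap]\label{lem:gap}
Let $\chi\ge0$ be smooth with compact support in $(\mu_1/2,\mu_*)$. Then $\sup_{t\le T_n}|\int\chi y\Phi\,d\mu|\to0$.
\end{lemma}

\begin{proof}
Let $\omega(\mu)$ be a cutoff that vanishes for $\mu\le\mu_1/4$ and equals $1$ for $\mu\ge\mu_1/2$. We may replace $\Phi$ by $\tilde\Phi=\int_0^\mu\omega w/r^2=\Phi+O(\eps)$. Let $\mathcal N=\int_0^\mu2\omega q^2/r^7$. We use \eqref{lag}, \eqref{viscsmall}, \eqref{wr2} and the identity $py=(\gamma-1)e_c$. Up to an error that tends to zero in $L^1_t$,
\[
\frac d{dt}\int\chi y\tilde\Phi=\int q\,(\chi\tilde\Phi)_\mu+\int\chi y\mathcal N.
\]
If $q$ is nondecreasing with values in $[0,G]$, then
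\[
\tilde\Phi\ge0,\qquad\mathcal N\le C\tilde\Phi,\qquad\int q(\chi\tilde\Phi)_\mu\le0.
\]
By Lemma~\ref{lem:oleinik}, these three inequalities hold along the sequence up to errors that tend to zero uniformly in time. Since $y>0$ and $\int y\le1$, Gronwall's lemma gives the result.
\end{proof}

\begin{proposition}[Rayleigh Collapse]\label{prop:limit}
Along a subsequence, there is a nonincreasing Lipschitz function $R:[0,T]\to[\delta,R_*]$ with $R(0)=R_*$ and the following properties.
\begin{enumerate}
\item[(i)] If $t_n\le T_n$, $t_n\to t$ and $\delta\le b<R(t)/2$, then $F(b,t_n)\to0$.
\item[(ii)] If $\delta\le b\le R_*/4$, then $I_b$ converges to $\frac12R^2|\dot R|\int_R^\infty\phi(r/b)r^{-2}dr$, weakly in $L^2_{\rm loc}(0,T)$.
\item[(iii)] For a.e.\ $s<t$ with $R(s)\le R_*/2$, we have $(R^{5/4}|\dot R|)(t)\ge\frac14(R^{5/4}|\dot R|)(s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
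The functions $V$ are monotone in $\mu$. By \eqref{lag} and \eqref{viscsmall}, they are equicontinuous in time with values in $L^2(\mu_1/4,\mu_*)$. On $(0,\mu_1)$ they converge to $2\mu$. Along a subsequence, $V$ thus converges in $C_tL^2_\mu$ and $q$ converges weakly in $L^2$. In this proof, unless the sequence is mentioned, $V$, $q$, $r$, $y$ and $\Phi$ denote the limits. We have
\[
V(\mu,t)=2\mu-\int_0^tq(\mu,s)\,ds.
\]
By Lemma~\ref{lem:oleinik}, $q$ is nondecreasing in $\mu$ and takes values in $[0,G]$. Hence $V$ is Lipschitz, and $y=V_\mu-1$ lies in $[0,1]$ and is nonincreasing in time. Along the sequence, $y$ converges weakly for every $t$, and $\Phi(\cdot,t)$ stays in a compact set of continuous functions. Lemma~\ref{lem:gap} therefore gives $y\Phi=0$ a.e.

Let $\mu_f(t)=\sup\{\mu\le\mu_*:V(\mu,t)=2\mu\}$. If $\mu>\mu_f(t)$, then $q(\mu,s)>0$ for a set of times $s<t$ of positive measure. For almost every such $s$, $y(\cdot,s)$ vanishes on $(\mu,\mu_*)$, and then so does $y(\cdot,t)$. It follows that
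\[
V=\min(2\mu,\ \mu+\mu_f(t)),\qquad q=Q(t)\,1_{\{\mu>\mu_f(t)\}},\qquad Q=-\dot\mu_f.
\]
Set $R=(6\mu_f)^{1/3}$. Then $Q=\frac12R^2|\dot R|$, and $R\ge\delta$ because $B_\delta$ is $\sigma$-calm. Along the sequence $I_b=\int\phi(r/b)qr^{-4}d\mu$, and (ii) follows.

To prove (i), we apply Lemmas~\ref{lem:oleinik} and~\ref{lem:gap} at the times $t_n$. Since $y(\cdot,t)=1$ on $(0,\mu_f(t))$, every limit of $\Phi(\cdot,t_n)$, and hence of $q(\cdot,t_n)$, vanishes on that interval. Thus $I_b(t_n)\to0$. As $I_b(0)\to0$, \eqref{mono} gives (i).

To prove (iii), let $\omega$ vanish for $\mu\le\mu_1/4$, equal $1$ on $[\mu_1/2,\mu_*/2]$, and then decrease to $\omega(\mu_*)=0$. We multiply \eqref{wr2} by $\omega$. The pressure term is nonnegative up to $O(\eps^2)$. By weak lower semicontinuity, the function
\[
J=\int\omega qr^{-4}\,d\mu=Q\int_{r>R}\omega r^{-2}\,dr
\]
satisfies, in the sense of distributions,
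\[
\dot J\ge2Q^2\int_{r>R}\omega r^{-5}\,dr\ge\frac Q{2R^3}\,J=-\frac{\dot R}{4R}\,J.
\]
The second inequality holds because $\omega$ is nonincreasing for $r>R$ and $R^{-4}-r^{-4}\ge R^{-3}(R^{-1}-r^{-1})$. Hence $JR^{1/4}$ is nondecreasing. If $R\le R_*/2$, then $\mu_f\le\mu_*/8$, and so $\omega=1$ for $R\le r\le\frac43R$. In that case $\frac18R|\dot R|\le J\le\frac12R|\dot R|$, which proves (iii).
\end{proof}

\subsection{Passing to the next scale}
We call a solution \emph{$\sigma$-collapsing} if the following two conditions hold:
\begin{itemize}
\item $B_1$ is $\sigma$-calm at time $0$;
\item either $T^*\le1$, or $B_{r_*}$ is not calm at some time in $[0,1]$.
\end{itemize}

\begin{proposition}[Induction Step]\label{prop:step}
There are numerical constants $\gamma_0\in(1,\frac{15}{14}]$, $\delta\in(0,\frac12)$, $\sigma_0\in(0,\frac18]$, $\eps_0>0$ and $C_1$ with the following property. Let $\gamma\le\gamma_0$, $\eps\le\eps_0$ and $\sigma\le\sigma_0$. Consider a $\sigma$-collapsing solution with $\cK(T)\le\eps^{-19}$ for all $T<\min(3,T^*)$, and set $\sigma'=\sigma+C_1\eps^{1/8}$. Then there is $t'\le\min(3,T^*)$ such that $B_\delta$ is $\sigma'$-calm on $[0,t')$ and one of the following holds:
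\begin{enumerate}
\item[(a)] $t'=T^*$;
\item[(b)] the solution restarted at $t'$ is $\sigma'$-collapsing in the units $a=\delta$, $\tau=\delta^{11/5}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $c_1=\frac14(R_*/4)^{9/4}$ and $c_2=\frac18\phi(1)c_19^{-1/4}$. Fix $\delta\le R_*/100$ so small that
\begin{equation}\label{deltachoice}
c_2\,\delta^{-1/4}\delta^{11/5}\ge2(18\delta)^2,
\end{equation}
and let $A=\delta^{-3}/c_0$. Let $T$ be the supremum of the times $t<\min(3,T^*)$ such that
\[
F(\tfrac12,t)<A\quad\text{and}\quad F(4\delta,t)<g_0(4\delta)^3/3.
\]
By Corollary~\ref{cor:core}, $B_\delta$ is $\sigma'$-calm on $[0,T)$, for a suitable $C_1$. If $T=T^*$, then (a) holds. So assume that $T<T^*$. To obtain (b), it suffices to find $t'\le T$ such that $B_{r_*\delta}$ cannot remain calm on $[t',t'+\delta^{11/5}]$. By \eqref{life}, this is the case for small $\eps$ if
\begin{equation}\label{goal}
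\delta^{11/5}I_b(t')\ge2b^2\quad\text{for some }b\in[\delta,\tfrac12].
\end{equation}
If $F(\frac12,T)=A$, then \eqref{mono} gives $I_{1/2}(T)\ge\delta^{-3}$, and \eqref{goal} holds.

Suppose now that no choice of $\gamma_0$, $\eps_0$, $\sigma_0$ works. We then obtain a sequence of solutions for which \eqref{goal} fails at all times $t'\le T_n$, and which satisfies \eqref{sequence} with $\sigma'$ in place of $\sigma$. Along a subsequence, either $T_n=3$ for all $n$, or $F(4\delta,T_n)=g_0(4\delta)^3/3$ for all $n$. Let $R$ and $T=\lim T_n$ be as in Proposition~\ref{prop:limit}. In the second case, (i) gives $R(T)\le8\delta$.

We claim that $R(\min(1,T))\le R_*/4$. If $T_n<1$ for infinitely many $n$, we are in the second case and the claim is clear. Otherwise $B_{r_*}$ fails to be calm at some time in $[0,1]$. Corollary~\ref{cor:core} then gives $F(4r_*,1)>g_0(4r_*)^3/3$, and (i) yields $R(1)\le8r_*=R_*/4$.

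Thus $R$ crosses the interval $[R_*/4,R_*/2]$ in a time at most $1$. On a set of positive measure during this crossing, $|\dot R|\ge R_*/4$. By (iii),
\[
R^{5/4}|\dot R|\ge c_1\quad\text{for a.e.\ }t\text{ such that }R(t)<R_*/4.
\]
Since $R$ stays positive, integration gives $T\le1+\frac{16}9<3$. So the second case holds, and $R(T)\le8\delta$.

Take $b=18\delta$. On the time interval where $8\delta<R<9\delta$, the weak limit of $I_b$ in (ii) is at least
\[
\tfrac14\phi(1)R|\dot R|\ge2c_2\delta^{-1/4}.
\]
For large $n$ there is therefore $t'\le T_n$ with $I_b(t')\ge c_2\delta^{-1/4}$. By \eqref{deltachoice}, \eqref{goal} holds, which is a contradiction.
\end{proof}

\subsection{Blow-up}
We now drop the normalization \eqref{standing} and return to arbitrary $\eps$ and $\kappa$.

\begin{theorem}[Finite Time Blow-up]\label{thm:main}
There is $\gamma_0>1$ with the following property. Let $1<\gamma\le\gamma_0$, $\eps>0$ and $\kappa>0$. Let $W\in C_c^\infty((1,2))$ be nonnegative and not identically zero. Then there are $\Lambda_0$ and $C$, depending only on $W$, such that the following holds whenever $\Lambda\ge\Lambda_0$ and $0<a\le(\gamma-1)\eps/(4\sqrt\kappa)$. The smooth solution of \eqref{mass}, \eqref{mom}, \eqref{eos} with the data
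\begin{equation}\label{data}
\rho_0=\frac12,\qquad\bu_0(\bx)=-\frac{\eps\Lambda}a\,W\Big(\frac{|\bx|}a\Big)\frac\bx{|\bx|}
\end{equation}
has a finite life span $T^*\le Ca^2/(\eps\Lambda)$, and
\[
\limsup_{t\uparrow T^*}\|\bu(t)\|_{L^\infty}=\infty,\qquad\tfrac38\le\rho(0,t)\le\tfrac58\quad\text{for all }t<T^*.
\]
The same conclusions hold for all smooth radial data in an $H^2$-neighborhood of \eqref{data}.
\end{theorem}

\begin{proof}
\emph{Normalization.} Define $\beta$ by $\frac\beta2\int W(r)\phi(r/2)\,dr=6$. We take $a$ as the unit of length and $\beta a^2/(\eps\Lambda)$ as the unit of time. In these units $w_0=\beta W$, the viscosity is $\eps=\beta/\Lambda$, and \eqref{standing} holds. For \eqref{data}, and for all radial data close to it in $H^2$, the ball $B_1$ is $\frac12\sigma_0$-calm and $I_2(0)\ge5$. Moreover $\|\bu_0\|_{L^2}+\|\rho_0-\frac12\|_{L^2}\le C$ and $\|\rho_0-\frac12\|_{L^\infty}\le\frac14$. By \eqref{life}, the solution is $\frac12\sigma_0$-collapsing if $\Lambda$ is large.

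\emph{The rough bound.} Let $T<\min(6,T^*)$, and let $\Pi$ be the convex function $\rho e_c$ minus its tangent at $\rho=\frac12$. The energy identity gives
\[
\sup_{t\le T}\int\big(\tfrac12\rho|\bu|^2+\Pi(\rho)\big)\,d\bx+\eps\iint\rho\big(|\nabla\bu|^2+|\nabla h|^2\big)\,d\bx\,dt\le C.
\]
We also have $\rho e_c\le\Pi+1$ and $|\nabla\sqrt{e_c}|\le|\nabla h|$. Multiplying \eqref{mass} by $\log(2\rho)$ gives $\iint|\nabla\rho|^2/\rho\le C\eps^{-2}$. For $f=w$ or $f=\sqrt{e_c}$, with norms in $L^2(B_1)$,
\[
\sup_{r\le1}r^2\rho|f|\le\int_0^1|\partial_r(r^2\rho f)|\,dr\le C\|\sqrt\rho\nabla f\|+C\|\sqrt\rho f\|\big(1+\|\nabla\sqrt\rho\|\big).
\]
Hence $\cK(T)\le C\eps^{-2}\le\eps^{-19}$.

\emph{Induction on scales.} We apply Proposition~\ref{prop:step} repeatedly. After $n$ steps the solution is restarted at a time $t_n$, in the units $\delta^n$ and $\delta^{11n/5}$, and $t_{n+1}-t_n\le3\delta^{11n/5}$. In particular all the times involved are at most $6$. The hypotheses persist, for the following reasons.
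\begin{itemize}
\item By \eqref{scaling}, the viscosity is $\eps_n=\eps\delta^{n/5}$, and \eqref{standing} still holds.
\item We have $\cK\le\delta^{-19n/5}\eps^{-19}=\eps_n^{-19}$.
\item The calmness parameter is at most $\frac12\sigma_0+C_1\sum_j\eps_j^{1/8}$, which is at most $\sigma_0$ if $\Lambda$ is large.
\end{itemize}
If alternative (a) occurs at some step, then $T^*\le6$. Otherwise the times $t_n$ tend to a limit $t_\infty\le\min(6,T^*)$. Suppose that $t_\infty<T^*$. Then the solution is smooth near $t_\infty$, and $|\rho(0,t_\infty)-\frac12|\le\frac18$. For large $n$, the ball of radius $r_*\delta^n$ is therefore calm on $[t_n,t_n+\delta^{11n/5}]$. This contradicts the fact that the $n$-th rescaled solution is collapsing. Hence $T^*=t_\infty\le6$. In both cases $|\rho(0,t)-\frac12|\le\frac18$ on $[0,T^*)$.

\emph{The velocity is unbounded.} Suppose that $|\bu|\le U$ on $[0,T^*)$. Constants may now depend on the solution. Then $\rho$ is bounded below. By \eqref{mass}, $\rho$ is also uniformly H\"older continuous in $\bx$, and $\rho-\frac12$ is bounded in $L^2$. Since $\rho$ is radial and $\rho(0,t)\le\frac58$, there are $0<r_1<r_2$ such that $\rho\le\frac34$ for $r\notin(r_1,r_2)$ and $t<T^*$.

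Let $c_s=\sqrt{p'(\rho)}$. The Riemann invariant $z=h+w$ satisfies
\[
\partial_tz-\Big(w+c_s+\frac{2\eps\rho_r}\rho\Big)z_r-\eps\Delta z=\frac{2c_sw}r-\frac{2\eps w}{r^2}-\eps\,\frac{h_{vv}}{\rho^4}\,\rho_r^2,
\]
and $h_{vv}$ is bounded below by a positive constant. Let $K=2U/r_1$. At a maximum of $z+Kr$ in $(r_1,r_2)$ we have $z_r=-K$ and $z_{rr}\le0$. The terms containing $c_s$ then have a nonpositive sum, and the term linear in $\rho_r$ is absorbed by the quadratic one. So $\partial_tz\le C$ at such a point. By the maximum principle $h$ is bounded, that is, $\sup\rho<1$. Thus $(\rho,\bm)$ stays in a compact subset of $(0,1)\times\R^3$, which contradicts $T^*<\infty$.
\end{proof}

\begin{remark}
The kinetic energy of \eqref{data} is proportional to $\eps^2\Lambda^2a$. For fixed $\eps$, $\kappa$ and $\Lambda$, it can be made arbitrarily small by decreasing $a$.
\end{remark}

\begin{corollary}\label{cor:full}
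There is an equation of state with strictly convex entropy and positive temperature such that, for every $\eps>0$, the system \eqref{mass}--\eqref{energy} has no global smooth solution for some smooth data that are constant outside a compact set and satisfy $\inf\rho_0>0$.
\end{corollary}

\begin{proof}
Take the specific entropy $\log(e-e_c)$ with $1<\gamma\le\gamma_0$, the data \eqref{data}, and any constant $e_0$ larger than the value of $e_c$ at $\rho=\frac12$. The density and the momentum solve \eqref{mass}--\eqref{mom}, so Theorem~\ref{thm:main} applies.
\end{proof}

\section{Discussion}\label{sec:discussion}

\subsection{Other regularizations}
In the notation of \cite{GP}, the parabolic regularization corresponds to $a=d=\eps$ and $\mathbb G=\eps\rho\nabla\bu$. For radial flows $\nabla\bu$ is symmetric. The solutions of Theorem~\ref{thm:main} therefore also solve the mass and momentum equations of the rotation invariant regularization in which $\nabla\bu$ is replaced by its symmetric part. So Corollary~\ref{cor:full} holds for that model too. After the change of velocity of \cite{Jungel}, they are also solutions with finite life span of the Korteweg system of \cite{HMZ,HGL}, with the pressure \eqref{eos} in place of $\rho^\gamma$.

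\subsection{Conclusions}
Uniform parabolicity, Galilean invariance, the minimum entropy principle and compatibility with all the generalized entropies do not together guarantee smoothness in three dimensions. The standing assumption of \cite{GP} can fail for a gas whose one-dimensional flows are all regular, and the failure is stable under radial perturbations.

The result has limitations. The pressure is barotropic and has a maximal density, so the ideal gas is not covered. The constant $\gamma_0$ comes from a compactness argument and is not explicit. The data depend on $\eps$ through their length scale, and nonradial perturbations are not considered. Finally, we have not excluded alternative (a) of Proposition~\ref{prop:step}. The proof shows that the velocity becomes infinite no later than the end of the collapse, but not that this first happens at the origin.

\appendix
\section{Kinetic entropies}\label{sec:app}
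In the variables $(y,w)$, the planar version of our system is the $p$-system with a power law. Its weak entropies have the kinetic representation of Lions, Perthame and Tadmor \cite{LPT}. We recall it here and derive the form of the entropy inequality that is used above.

\subsection{Entropy pairs}
Let $\nu$ and $\nu'$ be the probability densities on $(-1,1)$ that are proportional to $(1-\xi^2)^{\frac{3-\gamma}{2(\gamma-1)}}$ and to $(1-\xi^2)^{\frac{3-\gamma}{2(\gamma-1)}+1}$, respectively. We write $\av{\cdot}$ and $\av{\cdot}'$ for the corresponding averages in $\xi$, and we set $\zeta=h\xi=\sqrt{2e_c}\,\xi/\sqrt\alpha$. A direct computation gives
\begin{equation}\label{stein}
\av{\xi^2}=\alpha,\qquad\xi\nu=-\alpha\,\partial_\xi\nu',\qquad\nu=\nu'-\alpha\,\partial_\xi(\xi\nu').
\end{equation}
As $\gamma\to1$, the law of $\xi/\sqrt\alpha$ under either density tends to the standard Gaussian. Uniformly for $1<\gamma\le\frac{15}{14}$, we have
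\begin{equation}\label{moments}
\begin{gathered}
c(w^4+e_c^2)\le\av{(|w|+\zeta)_+^4},\\
\av{(|w|+|\zeta|)^4}'+\Big\langle\frac{(|w|+|\zeta|)^4}{1-\xi^2}\Big\rangle\le C(w^4+e_c^2).
\end{gathered}
\end{equation}

Let $S(s)$ be $s_+^2/2$ or $s_+^4/12$. In both cases $S'^2\le2SS''$. Define
\[
\eta(v,z)=\av{S(z+\zeta)},\qquad\psi(v,z)=p\,\av{S'(z+\zeta)}'.
\]
We have $\alpha hh_v=-p$ and $ph_v/h=\alpha p_v$. Together with \eqref{stein}, this gives
\begin{equation}\label{etaz}
\eta_z=\av{S'}=\av{S'+\alpha\zeta S''}',\qquad\psi_z=-\eta_v=p\av{S''}',\qquad\psi_v=p_v\eta_z.
\end{equation}
Consequently $\eta_{zz}=\av{S''}$, $\eta_{vz}=h_v\av{\xi S''}$ and $\eta_{vv}=h_v^2\av{S''}$.

\subsection{Entropy inequality with a barrier}

\begin{lemma}\label{lem:entropy}
Let $Z(\mu,t)$ be smooth, and let $\theta(\mu)\ge0$ be a weight with $\theta_\mu^2/\theta$ bounded. Set $\eta=\eta(v,\pm w-Z)$ and $\Gamma=2v/r^3$, and evaluate $S'$ and $S''$ at $\pm w+\zeta-Z$. If $\theta\eta$ has compact support in $\mu>0$, then
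\begin{equation}\label{entineq}
\begin{aligned}
\frac d{dt}\int\theta\eta\le{}&\int r^2p\,\big\langle\mp(\theta_\mu+\Gamma\theta)S'+\theta(\Gamma w\pm Z_\mu)S''\big\rangle'-\int\theta\av{S'}\Big(Z_t\pm\frac{2\eps w}{r^2}\Big)\\
&-\frac\eps2\int\theta\rho^2r^4w_\mu^2\av{(1-\xi^2)S''}+C\eps\int\rho^2r^4\Big(\theta Z_\mu^2\av{S''}+\frac{\theta_\mu^2}\theta\,\eta\Big).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We have $q_\mu=r^2(w_\mu+\Gamma w)$. By \eqref{lag} and \eqref{etaz},
\[
\eta_t=\pm r^2\partial_\mu\big[\psi(v,\pm w-Z)\big]+r^2\psi_z(\Gamma w\pm Z_\mu)-\eta_z\Big(Z_t\pm\frac{2\eps w}{r^2}\Big)+\eps(\eta_v\cA v\pm\eta_z\cA w).
\]
We multiply by $\theta$ and integrate by parts. Since $(r^2)_\mu=\Gamma r^2$, the first three terms give the first line of \eqref{entineq}. The last term gives
\[
-\eps\int\rho^2r^4\Big(\theta\mathcal D+\big\langle(\theta_\mu S'-\theta Z_\mu S'')(\pm w_\mu+\xi h_\mu)\big\rangle\Big),\qquad\mathcal D=\av{S''(w_\mu^2\pm2\xi w_\mu h_\mu+h_\mu^2)}.
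\]
The quantity $\mathcal D$ dominates both $\av{S''(\pm w_\mu+\xi h_\mu)^2}$ and $w_\mu^2\av{(1-\xi^2)S''}$. The second line of \eqref{entineq} follows from Young's inequality and $S'^2\le2SS''$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aronson} D.~G. Aronson, Non-negative solutions of linear parabolic equations, Ann. Scuola Norm. Sup. Pisa 22 (1968), 607--694.
\bibitem{BSRB} Z.~M. Boyd, E.~M. Schmidt, S.~D. Ramsey and R.~S. Baty, Collapsing cavities and converging shocks in non-ideal materials, arXiv:1712.07561.
\bibitem{BCG} T. Buckmaster, G. Cao-Labora and J. G\'omez-Serrano, Smooth imploding solutions for 3D compressible fluids, Forum Math. Pi 13 (2025).
\bibitem{CLZ} G.-Q. Chen, L. Liu and S. Zhu, Development of implosions of solutions to the three-dimensional degenerate compressible Navier--Stokes equations, arXiv:2603.10141.
\bibitem{CP} G.-Q. Chen and M. Perepelitsa, Vanishing viscosity solutions of the compressible Euler equations with spherical symmetry and large initial data, Comm. Math. Phys. 338 (2015), 771--800.
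\bibitem{CCS} K.~N. Chueh, C.~C. Conley and J.~A. Smoller, Positively invariant regions for systems of nonlinear diffusion equations, Indiana Univ. Math. J. 26 (1977), 373--392.
\bibitem{DiPerna} R.~J. DiPerna, Convergence of the viscosity method for isentropic gas dynamics, Comm. Math. Phys. 91 (1983), 1--30.
\bibitem{EEK} S. Eo, N. Eun and M.-J. Kang, Global existence of classical solutions to Brenner--Navier--Stokes--Fourier system for large data, arXiv:2605.07350.
\bibitem{Giaquinta} M. Giaquinta, Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems, Princeton University Press, 1983.
\bibitem{GP} J.-L. Guermond and B. Popov, Viscous regularization of the Euler equations and entropy principles, SIAM J. Appl. Math. 74 (2014), 284--305.
\bibitem{HG} X. Huang and Y. Gu, Formation of implosion singularities in 3D compressible Navier--Stokes--Korteweg equation, arXiv:2608.10554.
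\bibitem{HGL} X. Huang, Y. Gu and M. Lei, Global strong solutions with large initial data for the Cauchy problem of the multi-dimensional compressible Navier--Stokes--Korteweg system, arXiv:2602.10700.
\bibitem{HMZ} X. Huang, W. Meng and X. Zhang, Global regularity of the multi-dimensional compressible Navier--Stokes--Korteweg system with large initial data, arXiv:2602.00455.
\bibitem{Hunter} C. Hunter, On the collapse of an empty cavity in water, J. Fluid Mech. 8 (1960), 241--263.
\bibitem{NSF} Implosion for the three-dimensional full compressible Navier--Stokes equations, preprint, arXiv:2612.07259.
\bibitem{Jungel} A. J\"ungel, Effective velocity in compressible Navier--Stokes equations with third-order derivatives, Nonlinear Anal. 74 (2011), 2813--2818.
\bibitem{LPT} P.-L. Lions, B. Perthame and E. Tadmor, Kinetic formulation of the isentropic gas dynamics and $p$-systems, Comm. Math. Phys. 163 (1994), 415--431.
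\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On the implosion of a compressible fluid II: singularity formation, Ann. of Math. 196 (2022), 779--889.
\bibitem{Oleinik} O.~A. Oleinik, Discontinuous solutions of non-linear differential equations, Uspekhi Mat. Nauk 12 (1957), no.~3, 3--73.
\bibitem{Rayleigh} Lord Rayleigh, On the pressure developed in a liquid during the collapse of a spherical cavity, Philos. Mag. 34 (1917), 94--98.
\bibitem{Sideris} T.~C. Sideris, Formation of singularities in three-dimensional compressible fluids, Comm. Math. Phys. 101 (1985), 475--485.
\bibitem{Taylor} M.~E. Taylor, Partial Differential Equations III: Nonlinear Equations, 2nd ed., Springer, 2011.
\bibitem{WR} C.~C. Wu and P.~H. Roberts, Structure and stability of a spherical shock wave in a van der Waals gas, Quart. J. Mech. Appl. Math. 49 (1996), 501--543.
\bibitem{Zab} E.~I. Zababakhin, The collapse of bubbles in a viscous liquid, J. Appl. Math. Mech. 24 (1960), 1714--1717.
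\end{thebibliography}

\end{document}
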